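\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcounter{theoremintro}
\newtheorem{thmintro}[theoremintro]{Theorem}
\renewcommand*{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\id}{\operatorname{id}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ab}{\mathrm{ab}}

\title[Regularity of asymptotic lifts]{The optimal regularity of asymptotic lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Forough, Gardella and Thomsen proved that a completely positive contraction from a separable $C^*$-algebra into a quotient has a continuous family of lifts which is asymptotically linear, asymptotically completely positive and, for equivariant maps, asymptotically equivariant. We determine how regular the individual lifts can be. They can be made as regular as any one continuous lift, and they can be made bounded and linear exactly when some lift is Lipschitz on a ball. In general, continuity cannot be improved to uniform continuity: we construct an extension of a separable exact $C^*$-algebra with the approximation property by the compact operators for which no section is uniformly continuous on any ball. We also show that $C^*(\SL_3(\Z))\to C^*_r(\SL_3(\Z))$ has no bounded linear section, and that $C^*_r(\SL_3(\Z))$ fails Grothendieck's approximation property.
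\end{abstract}

\maketitle

\section{Introduction}

A surjective $*$-homomorphism between $C^*$-algebras always has a continuous section, by the Bartle--Graves theorem \cite{BG}. It has a completely positive linear section when the quotient is separable and nuclear, by the Choi--Effros theorem \cite{CE}. This paper is about how much of the second statement survives without nuclearity.

Let $G$ be a second countable locally compact group. A \emph{$G$-algebra} is a $C^*$-algebra with a point-norm continuous action of $G$, written $g\cdot a$. Let $q\colon A\to B$ be a surjective equivariant $*$-homomorphism of $G$-algebras, let $S$ be a separable $G$-algebra, and let $\psi\colon S\to B$ be a completely positive contraction. A \emph{lift} of $\psi$ is any map $\sigma\colon S\to A$, linear or not, with $q\circ\sigma=\psi$. A \emph{section} of $q$ is a lift of $\id_B$.

The main theorem of Forough, Gardella and Thomsen \cite[Theorem A]{FGT} provides a continuous family $(\Theta_t)_{t\geq1}$ of lifts of $\psi$ which is asymptotically linear and asymptotically completely positive, and which is asymptotically equivariant, or asymptotically of order zero, when $\psi$ has that property. Shulman \cite{Sh} gave a shorter proof and made each $\Theta_t$ contractive and positive. In both papers the maps $\Theta_t$ are in general only continuous, and the possibility of linear lifts is left open in the introduction of \cite{FGT}.

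Our first result reduces the regularity of the family to that of a single lift; see Theorem~\ref{thm:A} for the full statement.

\begin{thmintro}
In the above setting, let $\sigma$ be any continuous self-adjoint lift of $\psi$. There is an asymptotically linear and asymptotically completely positive continuous family $(\Theta_t)_{t\geq 1}$ of lifts of $\psi$ with the following properties.
\begin{itemize}
\item[(a)] For every homogeneous noncommutative polynomial $p$ of positive degree with matrix coefficients,
\[
\lim_{t\to\infty}\big\|p\big(g_1\cdot\Theta_t(s_1),\dots,g_l\cdot\Theta_t(s_l)\big)\big\|
=\big\|p\big(g_1\cdot\psi(s_1),\dots,g_l\cdot\psi(s_l)\big)\big\|,
\]
uniformly for $(g_i,s_i)$ in compact subsets of $G\times S$.
\item[(b)] $\|\Theta_t(s)-\Theta_t(s')\|\leq\|\sigma(s)-\sigma(s')\|$ for all $s,s'$ and $t$, and each $\Theta_t$ is linear, contractive, $n$-positive or completely positive if $\sigma$ is.
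\end{itemize}
A family of bounded linear lifts with these asymptotic properties exists if and only if $\psi$ has a lift which is Lipschitz on some ball. This is the case when $S$ has the bounded approximation property.
\end{thmintro}

The norm identities in \cite[Theorem A]{FGT} are instances of (a) in degrees one and two. Theorem~A is the easy half of the picture. It is proved by cutting down $\sigma$ with a quasicentral approximate unit, as in \cite{Ar,CH}; this device is applied to homogeneous polynomials in \cite{Sh}. The last two assertions rest on theorems of Godefroy--Kalton and of Ando and Choi--Effros.

Our main result says that the regularity guaranteed in general cannot be improved. A \emph{modulus} is a nondecreasing function $\omega\colon[0,\infty)\to[0,\infty)$ which tends to $0$ at $0$. A map $\sigma$ \emph{has modulus} $\omega$ if $\|\sigma(b)-\sigma(b')\|\leq\omega(\|b-b'\|)$ for all $b,b'$. Every uniformly continuous map on the closed unit ball $\Ball(B)$ has a modulus.

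\begin{thmintro}
There is an extension
\[
0\longrightarrow\mathcal K(\ell^2)\longrightarrow A\overset{q}{\longrightarrow}B\longrightarrow0,
\]
where $B$ is separable, exact and has the approximation property, such that no section of $q$ is uniformly continuous on any ball. Moreover, for every modulus $\omega$ and every $\theta\in(0,1)$ there is a finite set $F\subseteq\Ball(B)$ such that
\[
\max_{b\in F}\|q(\sigma(b))-b\|>\theta
\]
for every map $\sigma\colon\Ball(B)\to A$ with modulus $\omega$.
\end{thmintro}

The range of $\theta$ is optimal, as the zero map shows. Taking $G$ trivial and $\psi=\id_B$, we see that the maps $\Theta_t$ cannot in general be chosen uniformly continuous on any ball. Nor is there a family with a common modulus on $\Ball(B)$ which lifts $\psi$ only in the limit. Furthermore, the bounded approximation property in Theorem~A cannot be replaced by the approximation property, even together with exactness.

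Whether separable quotients of $C^*$-algebras always have bounded linear sections is a question going back to Andersen and Ando in the 1970s; see \cite[Section 2]{Pi}. It was answered very recently. Zhao and Dong \cite{ZD} proved that maximal operator spaces need not be locally reflexive, and by an observation of Ozawa this yields a separable $C^*$-algebra with an uncomplemented ideal isomorphic to $\mathcal K(\ell^2)$. So the absence of \emph{linear} sections is not new, although our proof is independent of \cite{ZD}. Uniform continuity is a much weaker demand: for instance, every quotient map defined on a uniformly convex Banach space has a section which is uniformly continuous on the unit ball \cite[Chapter 1]{BL}. Kalton \cite{Kal} showed that $\ell^\infty\to\ell^\infty/c_0$ has no uniformly continuous section, but this depends on nonseparability, since separable commutative $C^*$-algebras lift by \cite{CE}.

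Our last result shows that linear lifts already fail to exist for a familiar quotient map.

\begin{thmintro}
Let $\Gamma$ be a discrete group containing $\SL_3(\Z)$. Then the quotient map $C^*(\Gamma)\to C^*_r(\Gamma)$ has no bounded linear section, and $C^*_r(\Gamma)$ does not have the approximation property.
\end{thmintro}

Throughout, the approximation property is the Banach space one: the identity is a limit of bounded finite rank operators, uniformly on compact sets. Lafforgue and de la Salle \cite{LS} proved that $C^*_r(\SL_3(\Z))$ fails the operator space version, and the Banach space version is recorded as open in \cite{dlS}. Our proof runs the averaging scheme which Oppenheim \cite{Op} introduced for Banach property (T). The new point is that each step of the scheme can be carried out on cosets of abelian subgroups, where complete boundedness is automatic. We do not know whether $C^*(\SL_3(\Z))\to C^*_r(\SL_3(\Z))$ has a section which is uniformly continuous on the unit ball.

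The proof of Theorem~B is modelled on the recent construction in \cite{OA} of a separable Banach space which is not approximable in the sense of Kalton. That construction uses coloured regular graphs, a finite set of anchors, one exceptional direction at each vertex, and an average over edges, and each of these has a counterpart below. Its obstruction concerns maps into a Lipschitz-free space, whereas we need one for maps into matrix algebras. The steps are as follows.
\begin{enumerate}
\item[\textbf{Step 1:}] We colour a sequence of finite $k$-regular graphs $X_m$ with a fixed finite set of colours, so that the colour-matching product of any two of them is a forest (Lemma~\ref{lem:graphs}). The local lemma is used as in Osajda's labellings \cite{Os}.
\item[\textbf{Step 2:}] Using the parent maps of these forests, in the spirit of Pytlik and Szwarc \cite{PS}, we attach to each vertex $x$ a matrix on every \emph{later} graph. These matrices vary slowly with $x$, and up to $2/\sqrt k$ they depend only on the colours near $x$ (Lemma~\ref{lem:matrices}).
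\item[\textbf{Step 3:}] We assemble the matrices into an element $b(x)$ of a reduced crossed product, and map that algebra to the Calkin algebra (Lemma~\ref{lem:orderzero}). The use of cones for this purpose goes back to Kirchberg \cite{Ki}; see also \cite{Sh}.
\item[\textbf{Step 4:}] A uniformly continuous lift would provide, for $x\in X_m$, similar matrices on $X_m$ \emph{itself}. A summation by parts over the edges of $X_m$ rules this out (Proposition~\ref{prop:obstruction}).
\end{enumerate}

\section{Obstructions in Calkin algebras}\label{sec:calkin}

In this section we prove Theorem~B. Until the end of Proposition~\ref{prop:obstruction}, we fix an even integer $k\geq4$ and an integer $R\geq1$.

\subsection{Coloured graphs}

Let $\F$ be the free group on $k/2$ generators, and let $\Sigma$ be the set of generators and their inverses. We regard a finite quotient of $\F$ as a graph in which $y\sim sy$ for $s\in\Sigma$. Its girth is the length of a shortest nontrivial element of the kernel, and residual finiteness gives quotients of arbitrarily large girth. If the girth is at least $3$, the graph is simple and $k$-regular. We write $d$ for the graph distance.

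\begin{lemma}\label{lem:graphs}
There are a finite set $\mathcal C$, finite quotients $X_m$ of $\F$ of girth at least $m+2$, and colourings $c\colon X_m\to\mathcal C$, for $m\geq1$, such that:
\begin{itemize}
\item[(i)] $c$ is injective on every ball of radius $R+1$;
\item[(ii)] for $j<m$, the graph
\[
P_{j,m}=\{(z,y)\in X_j\times X_m\colon c(z)=c(y)\},
\]
in which $(z,y)\sim(z',y')$ when $z\sim z'$ and $y\sim y'$, is a forest.
\end{itemize}
\end{lemma}

\begin{proof}
Take $\mathcal C=\mathcal C'\times\mathcal C''$ with $|\mathcal C'|=k^{2R+3}$ and $|\mathcal C''|=2k^2$. Balls of radius $2R+2$ have at most $|\mathcal C'|$ points. So in any $k$-regular graph we can choose the first component of $c$ greedily to obtain (i).

Suppose that $X_1,\dots,X_{m-1}$ have been chosen and coloured, and have $N$ vertices in total. Choose $\ell\geq m+2$ with $eN\ell^2\leq2^\ell$, and choose $X_m$ of girth greater than $\ell$. Call a word in $(\mathcal C'')^\ell$ \emph{old} if it can be read along a walk with $\ell$ vertices in some $X_j$ with $j<m$. There are at most $Nk^\ell$ old words.

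Give the vertices of $X_m$ independent, uniformly distributed colours in $\mathcal C''$. A nonbacktracking walk with $\ell$ vertices in $X_m$ has distinct vertices, so it reads an old word with probability at most $p=N(2k)^{-\ell}$. It shares a vertex with at most $D=\ell^2k^\ell$ such walks, itself included. The Lov\'asz local lemma \cite[Corollary 5.1.2]{AS} states that if each of finitely many events has probability at most $p$ and is mutually independent of all but at most $D-1$ of the others, and $epD\leq1$, then with positive probability none occurs. Here $epD=eN\ell^22^{-\ell}\leq1$. We can therefore colour $X_m$ so that no nonbacktracking walk reads an old word.

A cycle in $P_{j,m}$ would give a nonbacktracking walk $(z_i,y_i)_{i=1}^\ell$ in $P_{j,m}$. If $y_{i-1}=y_{i+1}$, then $z_{i-1}$ and $z_{i+1}$ are neighbours of $z_i$ with the same colour, so they are equal by (i), which is impossible. Hence $(y_i)$ is nonbacktracking. It reads the same word as $(z_i)$, a contradiction.
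\end{proof}

Choose a root in each component of each $P_{j,m}$, and write $(z,y)\to(z',y')$ when $(z,y)$ is the parent of $(z',y')$. Thus every edge has one orientation, and every vertex has at most one parent. For $x,z\in X_j$, set
\[
w(x,z)=\max\{0,\,1-d(x,z)/R\}.
\]
For $x\in X_j$ and $m>j$, define a matrix on $\ell^2(X_m)$ by
\begin{equation}\label{eq:am}
a_m(x)=\frac1{\sqrt k}\sum_{(z,y)\to(z',y')}w(x,z)\,e_{y,y'},
\end{equation}
where the sum runs over the edges of $P_{j,m}$ and the $e_{y,y'}$ are matrix units. For $m\leq j$, set $a_m(x)=0$.

Let $X=\bigsqcup_mX_m$. The \emph{type} of $x\in X_j$ is the set
\[
\big\{(c(z),c(z'),d(x,z))\colon z,z'\in X_j,\ z\sim z',\ d(x,z)<R\big\}.
\]
There are finitely many types. Choose a finite set $X^0\subseteq X_1\cup\dots\cup X_{m_0}$ containing exactly one vertex of each type that occurs. Write $\bar x$ for the element of $X^0$ with the same type as $x$.

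We say that a matrix has \emph{size} $(\alpha,\beta)$ if the absolute values of its entries sum to at most $\alpha$ in each row and to at most $\beta$ in each column. By the Schur test, its norm is then at most $\sqrt{\alpha\beta}$. For $y\in X_m$ and a matrix $T$ on $\ell^2(X_m)$, set
\[
\varphi_y(T)=\frac1{\sqrt k}\sum_{y'\sim y}(T_{y,y'}-T_{y',y}).
\]

\begin{lemma}\label{lem:matrices}
Let $x\sim x'$ be vertices of $X_j$.
\begin{itemize}
\item[(i)] For all $m$, the matrix $a_m(x)$ has size $(\sqrt k,1/\sqrt k)$.
\item[(ii)] For all $m$, the matrix $R\,(a_m(x)-a_m(x'))$ has size $(\sqrt k,1/\sqrt k)$.
\item[(iii)] For $m>\max\{j,m_0\}$, the matrix $a_m(x)-a_m(\bar x)$ has size $(2/\sqrt k,2/\sqrt k)$.
\item[(iv)] For $m>m_0$ and $y\in X_m$, we have $\varphi_y(a_m(\bar y))\geq1-2/k$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) and (ii). We may assume that $m>j$. The weights $w(x,z)$ and $R(w(x,z)-w(x',z))$ have modulus at most $1$, and they vanish unless $d(x,z)\leq R$. In a term of \eqref{eq:am} with $d(x,z)\leq R$, we have $d(x,z')\leq R+1$. Hence $z'$ is determined by $y'$, by Lemma~\ref{lem:graphs}(i), and then $(z,y)$ is determined as the parent of $(z',y')$. So each column receives at most one term. Each row has at most $k$ nonzero entries, because $y\sim y'$ in every term.

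(iii) Suppose that the $(y,y')$ entries of $a_m(x)$ and $a_m(\bar x)$ differ. One of them is nonzero, so $y\sim y'$, and the common type of $x$ and $\bar x$ contains a triple $(c(y),c(y'),n)$ with $n<R$. Let $z,z'$ be the unique vertices of colours $c(y),c(y')$ within distance $R+1$ of $x$, and let $v,v'$ be the corresponding vertices near $\bar x$. Then $z\sim z'$, $v\sim v'$ and $d(x,z)=d(\bar x,v)=n$.

The entry of $a_m(x)$ equals $(1-n/R)/\sqrt k$ if $(z,y)\to(z',y')$, and equals $0$ if $(z',y')\to(z,y)$. The same holds for $a_m(\bar x)$ with $v,v'$ in place of $z,z'$. So the two edges have opposite orientations. In particular, $(z',y')$ is the parent of $(z,y)$, or $(v',y')$ is the parent of $(v,y)$. Since $z$ and $v$ depend only on $y$, there are at most two such $y'$ for each $y$. Symmetrically, there are at most two such $y$ for each $y'$. The entries differ by at most $1/\sqrt k$, and (iii) follows.

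(iv) The triples with last coordinate $0$ show that $y$ and $\bar y$ have the same colour, and that their neighbours carry the same $k$ colours. Thus $(\bar y,y)$ has $k$ neighbours in its forest, one over each $y'\sim y$, and at least $k-1$ of them are its children. Since $w(\bar y,\bar y)=1$, row $y$ of the nonnegative matrix $a_m(\bar y)$ has sum at least $(k-1)/\sqrt k$. By (i), column $y$ has sum at most $1/\sqrt k$.
\end{proof}

Write $\Av_y$ for the average over $y\in X_m$, and $\|\cdot\|_2$ for the Hilbert--Schmidt norm given by the normalized trace $\mathrm{tr}_m$ on $\mathcal B(\ell^2(X_m))$.

\begin{lemma}\label{lem:tests}
Let $T$ and $T_y$, for $y\in X_m$, be matrices on $\ell^2(X_m)$. Then
\[
|\varphi_y(T)|\leq2\|T\|,\qquad \Av_y|\varphi_y(T)|\leq2\|T\|_2,
\]
and
\[
|\Av_y\varphi_y(T_y)|\leq\sqrt k\,\max_{y\sim y'}\|T_y-T_{y'}\|.
\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, $|\varphi_y(T)|$ is at most the sum of the Euclidean norms of row $y$ and column $y$ of $T$. This gives the first two estimates. The third follows from the identity
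\[
\sum_y\varphi_y(T_y)=\frac1{\sqrt k}\sum_y\sum_{y'\sim y}(T_y-T_{y'})_{y,y'},
\]
which is obtained by exchanging the names $y$ and $y'$ in the negative terms.
\end{proof}

\subsection{Maps without uniformly continuous lifts}

For a Hilbert space $H$, let $q_H\colon\mathcal B(H)\to Q(H)$ be the quotient map onto the Calkin algebra. In the next two results, $H=\ell^2(X)$.

The group $\F$ acts on $X$ by left translation. For $x\in X$ and $s\in\Sigma$, define $f_{x,s}\in\ell^\infty(X)$ by $f_{x,s}(y)=a_m(x)_{y,s^{-1}y}$ for $y\in X_m$. Let $D\subseteq\ell^\infty(X)$ be the smallest $\F$-invariant unital $C^*$-subalgebra containing $c_0(X)$ and all the $f_{x,s}$. It is separable. Form the full and the reduced crossed products
\[
\mathcal A=D\rtimes\F,\qquad S_{k,R}=(D/c_0(X))\rtimes_r\F,
\]
and let $\rho\colon\mathcal A\to S_{k,R}$ be the canonical surjection. Write $u_g$, for $g\in\F$, for the canonical unitaries. Let $\pi_m$ be the representation of $\mathcal A$ on $\ell^2(X_m)$ in which $D$ acts by multiplication and $u_g\delta_y=\delta_{gy}$. Set
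\[
a(x)=\sum_{s\in\Sigma}f_{x,s}u_s\in\mathcal A,\qquad b(x)=\rho(a(x))\in S_{k,R}.
\]
Then $\pi_m(a(x))=a_m(x)$.

Recall that a completely positive map has \emph{order zero} if it sends orthogonal positive elements to orthogonal elements.

\begin{lemma}\label{lem:orderzero}
For $x\sim x'$ in $X$, we have
\begin{equation}\label{eq:b}
\|b(x)\|\leq1,\qquad\|b(x)-b(x')\|\leq\frac1R,\qquad\|b(x)-b(\bar x)\|\leq\frac2{\sqrt k}.
\end{equation}
Moreover, there are positive contractions $h_m$ on $\ell^2(X_m)$ with $\|1-h_m\|_2\to0$ such that
\[
\psi_{k,R}(\rho(a))=q_H\Big(\bigoplus_mh_m\pi_m(a)h_m\Big),\qquad a\in\mathcal A,
\]
defines a completely positive contraction $\psi_{k,R}\colon S_{k,R}\to Q(H)$ of order zero.
\end{lemma}

\begin{proof}
Let $a=\sum_{s\in\Sigma}f_su_s$ with $f_s\in D$. Write $f_s=f_s'|f_s|^{1/2}$, where $f'_s\in D$ and $|f'_s|=|f_s|^{1/2}$. The Cauchy--Schwarz inequality for rows and columns gives
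\[
\|\rho(a)\|^2\leq\Big\|\rho\Big(\sum_s|f_s|\Big)\Big\|\,\Big\|\rho\Big(\sum_su_s^*|f_s|u_s\Big)\Big\|.
\]
On $X_m$, the two functions on the right are the absolute row sums and the absolute column sums of $\pi_m(a)$. So if $\pi_m(a)$ has size $(\alpha,\beta)$ for all large $m$, then $\|\rho(a)\|\leq\sqrt{\alpha\beta}$. Now \eqref{eq:b} follows from Lemma~\ref{lem:matrices}.

Let $E\colon\mathcal A\to D$ be the canonical conditional expectation. We have
\[
\lim_{m\to\infty}\big(\mathrm{tr}_m(\pi_m(a))-\Av_{y}E(a)(y)\big)=0
\]
for all $a\in\mathcal A$. Indeed, this holds for $a=fu_g$ because the girth of $X_m$ tends to infinity, and it extends by linearity and continuity. If $a\in\ker\rho$, then $E(a^*a)\in c_0(X)$, and therefore $\|\pi_m(a)\|_2\to0$.

Let $(e_n)$ be an approximate unit of positive contractions for $\ker\rho$ which is quasicentral in $\mathcal A$ \cite{Ar}. Choose $n(m)\to\infty$ so slowly that $\|\pi_m(e_{n(m)})\|_2\to0$, and set $h_m=1-\pi_m(e_{n(m)})$. The completely positive contraction $a\mapsto q_H(\bigoplus_mh_m\pi_m(a)h_m)$ vanishes on $\ker\rho$, so it descends to $S_{k,R}$. By quasicentrality, $h=q_H(\bigoplus_mh_m)$ commutes with $q_H(\bigoplus_m\pi_m(a))$ for all $a$. Hence $\psi_{k,R}(b)\psi_{k,R}(b')=h^2\psi_{k,R}(bb')$, and $\psi_{k,R}$ has order zero.
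\end{proof}

The next proposition contains the obstruction.

\begin{prop}\label{prop:obstruction}
If $\sigma\colon\Ball(S_{k,R})\to\mathcal B(H)$ has modulus $\omega$, then
\[
\max_{x\in X^0}\big\|q_H(\sigma(b(x)))-\psi_{k,R}(b(x))\big\|\geq\frac12-\frac1k-\omega\Big(\frac2{\sqrt k}\Big)-\frac{\sqrt k}2\,\omega\Big(\frac1R\Big).
\]
\end{prop}

\begin{proof}
Denote the left-hand side by $\eta$, and let $\sigma_m(b)$ be the compression of $\sigma(b)$ to $\ell^2(X_m)$. The compressions of a compact operator tend to zero in norm, and $X^0$ is finite. Hence
\[
\max_{x\in X^0}\|\sigma_m(b(x))-h_ma_m(x)h_m\|\leq\eta+o(1)\qquad\text{as }m\to\infty.
\]
For $y\in X_m$, set $T_y=\sigma_m(b(y))$. By \eqref{eq:b}, for all $y\sim y'$ in $X_m$ we have
\begin{align*}
\|T_y-T_{y'}\|&\leq\omega(1/R),\\
\|T_y-h_ma_m(\bar y)h_m\|&\leq\omega(2/\sqrt k)+\eta+o(1),
\end{align*}
where the error term does not depend on $y$. By Lemma~\ref{lem:tests} and the bound $\|a_m(x)\|\leq1$, we also have
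\begin{align*}
\Av_y\big|\varphi_y\big(a_m(\bar y)-h_ma_m(\bar y)h_m\big)\big|
&\leq\sum_{x\in X^0}2\,\|a_m(x)-h_ma_m(x)h_m\|_2\\
&\leq4\,|X^0|\,\|1-h_m\|_2=o(1).
\end{align*}
Combining these estimates with Lemma~\ref{lem:matrices}(iv) and Lemma~\ref{lem:tests}, we get
\begin{align*}
1-\frac2k\leq\Av_y\varphi_y(a_m(\bar y))
&\leq|\Av_y\varphi_y(T_y)|+2\,\omega(2/\sqrt k)+2\eta+o(1)\\
&\leq\sqrt k\,\omega(1/R)+2\,\omega(2/\sqrt k)+2\eta+o(1).
\end{align*}
Let $m\to\infty$.
\end{proof}

We now let $k$ and $R$ vary.

\begin{proof}[Proof of Theorem~B]
Write $H_{k,R}$ for the space $\ell^2(X)$ constructed from the pair $(k,R)$. Let $\iota\in C_0(0,1]$ be the identity function. By \cite[Corollary 4.1]{WZ}, a completely positive contraction of order zero has the form $s\mapsto\Psi(\iota\otimes s)$ for a $*$-homomorphism $\Psi$ defined on the cone. Let $\Psi_{k,R}\colon C_0(0,1]\otimes S_{k,R}\to Q(H_{k,R})$ correspond in this way to $\psi_{k,R}$. Set
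\[
H=\bigoplus_{k,R}H_{k,R},\qquad B=\bigoplus_{k,R}C_0(0,1]\otimes S_{k,R},
\]
the latter being the $c_0$-sum. The algebras $Q(H_{k,R})$ are mutually orthogonal corners of $Q(H)$, so the maps $\Psi_{k,R}$ add up to a $*$-homomorphism $\Psi\colon B\to Q(H)$. Define
\[
A=\{(T,b)\in\mathcal B(H)\oplus B\colon q_H(T)=\Psi(b)\},\qquad q(T,b)=b.
\]
Then $q$ is surjective, its kernel is $\mathcal K(H)$, and $B$ and $H$ are separable.

\emph{Exactness and the approximation property.} Both properties pass to $c_0$-sums, and each summand of $B$ has the form $C_0(Z)\rtimes_r\F$. This algebra is exact because $\F$ is exact \cite[Theorem 10.2.9]{BO}. Since $\F$ is weakly amenable \cite[Section 12.3]{BO}, there are finitely supported functions $\phi_n$ on $\F$ which tend to $1$ pointwise and have uniformly bounded Herz--Schur norms. The maps $M_n\colon fu_g\mapsto\phi_n(g)fu_g$ are uniformly bounded on $C_0(Z)\rtimes_r\F$, and so they tend to the identity uniformly on compact sets. The range of $M_n$ lies in $\sum_{g\in\supp\phi_n}C_0(Z)u_g$. This subspace is isomorphic to a finite direct sum of copies of $C_0(Z)$, so it has the approximation property. Composing $M_n$ with finite rank operators on it shows that $C_0(Z)\rtimes_r\F$ has the approximation property.

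\emph{The estimate for $\theta=1/3$.} Given $\omega$, choose first $k$ and then $R$ so that the right-hand side in Proposition~\ref{prop:obstruction} exceeds $1/3$. Set $F=\{\iota\otimes b(x)\colon x\in X^0\}$, in the summand indexed by $(k,R)$. Let $\sigma\colon\Ball(B)\to A$ have modulus $\omega$. For $s\in\Ball(S_{k,R})$, let $\sigma'(s)$ be the compression to $H_{k,R}$ of the first coordinate of $\sigma(\iota\otimes s)$. Then $\sigma'$ has modulus $\omega$. Moreover, $q_{H_{k,R}}(\sigma'(s))-\psi_{k,R}(s)$ is a compression of $\Psi\big(q(\sigma(\iota\otimes s))-\iota\otimes s\big)$. Proposition~\ref{prop:obstruction} therefore gives $\max_{b\in F}\|q(\sigma(b))-b\|>1/3$.

\emph{The estimate for all $\theta<1$.} Suppose that it fails for some $\omega$ and $\theta$. Then for each finite $F\subseteq\Ball(B)$ there is a map $\sigma_F$ with modulus $\omega$ such that $\|q(\sigma_F(b))-b\|\leq\theta$ on $F$. We claim that for each $n\geq1$ the same holds with $\theta^n$ in place of $\theta$, for some modulus $\omega_n$ independent of $F$.

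Let $\tau$ have modulus $\omega_n$ and error at most $\theta^n$ on $F$. Let $r\colon B\to\Ball(B)$ be the radial retraction, which is $2$-Lipschitz, and set
\[
\delta(b)=r\big(\theta^{-n}(b-q(\tau(b)))\big),\qquad\tau'=\tau+\theta^n\,\sigma_{\delta(F)}\circ\delta.
\]
For $b\in F$, we have $b-q(\tau'(b))=\theta^n\big(\delta(b)-q(\sigma_{\delta(F)}(\delta(b)))\big)$, which has norm at most $\theta^{n+1}$. Also, $\tau'$ has the modulus
\[
\omega_{n+1}(t)=\omega_n(t)+\theta^n\omega\big(2\theta^{-n}(t+\omega_n(t))\big).
\]
This proves the claim. For $\theta^n\leq1/3$, it contradicts the previous step.

Finally, suppose that a section $\sigma$ is uniformly continuous on $b_0+\varepsilon\Ball(B)$. Then $b\mapsto\varepsilon^{-1}(\sigma(b_0+\varepsilon b)-\sigma(b_0))$ is a uniformly continuous section on $\Ball(B)$, which we have just excluded.
\end{proof}

\section{Asymptotic lifts with prescribed regularity}\label{sec:lifts}

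In this section we prove Theorem~A, using the terminology of \cite{FGT}.

\begin{defn}
A family of maps $\Theta_t\colon S\to A$, for $t\geq1$, is \emph{continuous} if it is equicontinuous and $t\mapsto\Theta_t(s)$ is continuous for every $s$. It is \emph{asymptotically linear} if $\Theta_t(\lambda s+\lambda's')-\lambda\Theta_t(s)-\lambda'\Theta_t(s')\to0$ for all $s,s'\in S$ and $\lambda,\lambda'\in\mathbb C$. It is \emph{asymptotically completely positive} if in addition each $\Theta_t$ is self-adjoint, meaning that $\Theta_t(s^*)=\Theta_t(s)^*$, and the negative part of $(\Theta_t\otimes\id_{M_n})(s)$ tends to zero for every $n$ and every positive $s\in M_n(S)$.
\end{defn}

Continuous lifts exist by \cite{BG}. Replacing $\sigma(s)$ with $\frac12(\sigma(s)+\sigma(s^*)^*)$ makes a lift self-adjoint, and it preserves continuity, linearity, and any modulus on the unit ball.

\begin{thm}\label{thm:A}
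Let $G$ be a second countable locally compact group, and let $q\colon A\to B$ be a surjective equivariant $*$-homomorphism of $G$-algebras with kernel $I$. Let $S$ be a separable $G$-algebra, and let $\psi\colon S\to B$ be a completely positive contraction.

For every continuous self-adjoint lift $\sigma$ of $\psi$, there is a continuous path $(e_t)_{t\geq1}$ of positive contractions in $I$ such that
\[
\Theta_t(s)=(1-e_t)\sigma(s)(1-e_t)
\]
defines an asymptotically completely positive continuous family of lifts of $\psi$ satisfying \textup{(a)} and \textup{(b)} of Theorem~A. If $I$ is $\sigma$-unital, we can also arrange that $\Theta_t(s)x\to0$ for all $s\in S$ and $x\in I$.

Moreover, the following are equivalent, and they hold if $S$ has the bounded approximation property:
\begin{enumerate}
\item there is such a family consisting of bounded linear maps;
\item $\psi$ has a bounded linear lift;
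\item $\psi$ has a lift which is Lipschitz on some ball.
\end{enumerate}
\end{thm}

\begin{proof}
Let $A_0\subseteq A$ be a separable $G$-invariant $C^*$-subalgebra containing $\sigma(S)$. If $I$ is $\sigma$-unital, we also include a strictly positive element of $I$. Set $I_0=I\cap A_0$. By Kasparov's lemma \cite[Lemma 1.4]{Kas}, the ideal $I_0$ has an approximate unit $(e_n)$ of positive contractions such that $\|e_na-ae_n\|\to0$ for all $a\in A_0$, and $\|g\cdot e_n-e_n\|\to0$ uniformly for $g$ in compact sets. Interpolate linearly to obtain $(e_t)_{t\geq1}$, and put $h_t=1-e_t$. Then $\Theta$ is a continuous family of self-adjoint lifts, and (b) is immediate. If $I$ is $\sigma$-unital, then $h_tx\to0$ for all $x\in I$, and so $\Theta_t(s)x\to0$.

For $j\geq1$, $a\in M_n(A_0)$ and $x\in M_n(I_0)$, we have
\[
\|q(a)\|\leq\|h_t^ja\|\leq\|a+x\|+\|h_tx\|,
\]
where $q$ and $h_t$ act entrywise. Hence $\|h_t^ja\|\to\|q(a)\|$. The functions $a\mapsto\|h_t^ja\|$ are $1$-Lipschitz, so the convergence is uniform on compact sets.

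Let $p$ be homogeneous of degree $j\geq1$, and let the pairs $(g_i,s_i)$ range over a compact set. The elements $g_i\cdot\sigma(s_i)$ then range over a compact subset of $A_0$. By asymptotic invariance and quasicentrality,
\[
p\big(g_1\cdot\Theta_t(s_1),\dots,g_l\cdot\Theta_t(s_l)\big)-h_t^{2j}\,p\big(g_1\cdot\sigma(s_1),\dots,g_l\cdot\sigma(s_l)\big)\longrightarrow0
\]
uniformly. Together with the previous paragraph, this proves (a). Asymptotic linearity is the case $p=x_1-\lambda x_2-\lambda'x_3$.

If $s\in M_n(S)$ is positive, lift $(\psi\otimes\id_{M_n})(s)$ to a positive element $a\in M_n(A_0)$. Then $(\sigma\otimes\id_{M_n})(s)-a$ lies in $M_n(I_0)$, so $(\Theta_t\otimes\id_{M_n})(s)-h_tah_t\to0$. Since $h_tah_t\geq0$, the family is asymptotically completely positive.

The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are trivial, and $(2)\Rightarrow(1)$ follows from the first part. Assume (3). After translating and rescaling, we have a Lipschitz lift $\sigma$ on $\Ball(S)$ with $\sigma(0)=0$. Then $s\mapsto\|s\|\sigma(s/\|s\|)$, with value $0$ at $0$, is a Lipschitz lift on all of $S$. So the surjection
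\[
\{(a,s)\in A\oplus S\colon q(a)=\psi(s)\}\longrightarrow S
\]
has a Lipschitz right inverse. By \cite[Corollary 3.2]{GK}, a quotient map onto a separable real Banach space which has a Lipschitz right inverse also has a bounded linear one. This gives a bounded real-linear lift $L$ of $\psi$, and $s\mapsto\frac12(L(s)-iL(is))$ is a complex-linear lift.

Finally, closed two-sided ideals of $C^*$-algebras are $M$-ideals. The Ando--Choi--Effros theorem \cite[Theorem II.2.1]{HWW} states that a bounded operator from a separable Banach space with the bounded approximation property into a quotient by an $M$-ideal has a bounded linear lift. This proves the last assertion.
\end{proof}

In particular, the algebra $B$ of Theorem~B has the approximation property but not the bounded approximation property.

\section{Linear sections and $\SL_3(\Z)$}\label{sec:sl3}

In this section we prove Theorem~C. Let $\Gamma=\SL_3(\Z)$, let $\lambda$ be its left regular representation, and let $\tau$ be the canonical trace. We use $C$ for absolute constants.

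\begin{defn}
An element of $\mathbb C[\Gamma]$ is an \emph{atom} if it has the form $gf_0g'$, where $g,g'\in\Gamma$, the function $f_0$ is supported in an abelian subgroup $\Lambda$, and $|\sum_sf_0(s)\chi(s)|\leq1$ for every character $\chi$ of $\Lambda$. For $f\in\mathbb C[\Gamma]$, let $\|f\|_{\ab}$ be the infimum of $\sum_i|c_i|$ over all finite decompositions $f=\sum_ic_if_i$ into atoms.
\end{defn}

We have $\|\lambda(f)\|\leq\|f\|_{\ab}\leq\|f\|_1$, and $\|\mu f\mu'\|_{\ab}\leq\|f\|_{\ab}$ for finitely supported probability measures $\mu$ and $\mu'$.

Let $N$ be a von Neumann algebra with a faithful normal tracial state $\tau_N$, and let $\pi$ be a homomorphism from $\Gamma$ to its unitary group. For a bounded linear map $T\colon C^*_r(\Gamma)\to N$ and $f\in\mathbb C[\Gamma]$, set
\[
\langle f,T\rangle=\sum_sf(s)\,\tau_N\big(\pi(s)^*T(\lambda(s))\big).
\]
Let $K_f$ be the closed unit ball of the span of $\{\lambda(s)\colon s\in\supp f\}$. It is compact.

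\begin{lemma}\label{lem:atoms}
If $f$ is an atom, then $|\langle f,T\rangle|\leq\sup_{b\in K_f}\|T(b)\|$. Consequently, $|\langle f,T\rangle|\leq\|T\|\,\|f\|_{\ab}$ for all $f\in\mathbb C[\Gamma]$.
\end{lemma}

\begin{proof}
Write $f=gf_0g'$ as in the definition. Let $E$ be the trace-preserving conditional expectation from $N$ onto the abelian algebra $M=\pi(\Lambda)''$, and set
\[
T'(b)=E\big(\pi(g)^*\,T(\lambda(g)b\lambda(g'))\,\pi(g')^*\big).
\]
Then $\langle f,T\rangle=\tau_N(v)$, where $v=\sum_sf_0(s)\pi(s)^*T'(\lambda(s))\in M$. For every character $\xi$ of the $C^*$-algebra $M$, we have
\[
\xi(v)=\xi(T'(b_\xi)),\qquad\text{where }b_\xi=\sum_sf_0(s)\overline{\xi(\pi(s))}\,\lambda(s).
\]
Since $\xi\circ\pi$ is a character of $\Lambda$, we have $\|b_\xi\|\leq1$, and so $\lambda(g)b_\xi\lambda(g')\in K_f$. Therefore $\|v\|\leq\sup_{b\in K_f}\|T(b)\|$.
\end{proof}

Let $e_{ij}(u)\in\Gamma$ be the elementary matrices, and for integers $a\geq0$ set
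\[
\mu_{ij}(a)=2^{-a}\sum_{0\leq u<2^a}e_{ij}(u)\in\mathbb C[\Gamma].
\]
The next lemma gives versions, for the norm $\|\cdot\|_{\ab}$, of Oppenheim's estimates in the Heisenberg group \cite[Section 5]{Op}. Quadratic phases on abelian subgroups were used for a related purpose by Liao \cite{Li}.

\begin{lemma}\label{lem:moves}
Let $i,j,l$ be distinct, and write $X_a=\mu_{ij}(a)$, $Y_b=\mu_{jl}(b)$ and $Z_m=\mu_{il}(m)$. Let $h\geq1$ be an integer.
\begin{itemize}
\item[(i)] If $m\geq a+b+h$, then $\|X_aZ_mY_b-Y_bZ_mX_a\|_{\ab}\leq2^{1-h}$.
\item[(ii)] If $a,b\geq2h$ and $h\leq m\leq a+b-3h$, then
\[
\|X_a(Z_{m+1}-Z_m)Y_b\|_{\ab}\leq C2^{-h/2},
\]
and the same holds with $X_a$ and $Y_b$ interchanged.
\end{itemize}
\end{lemma}

\begin{proof}
Write $x=e_{ij}$, $y=e_{jl}$ and $z=e_{il}$. The elements $z(\cdot)$ commute with all $x(u)$ and $y(v)$, and $x(u)y(v)=y(v)x(u)z(uv)$. For $0\leq u<2^a$ and $0\leq v<2^b$, we have $\|z(uv)Z_m-Z_m\|_1\leq2^{1+a+b-m}$. This proves (i).

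For (ii), the hypotheses allow us to choose positive integers $u\leq2^{a-2h}$ and $v\leq2^{b-2h}$, both powers of two, with $uv=2^{m-h}$. Set
\[
W=2^{-h}\sum_{0\leq w<2^h}x(wu)y(wv).
\]
For $0\leq w<2^h$, translation by $x(wu)$ changes $X_a$ by at most $2^{1-h}$ in the $\ell^1$-norm, and similarly for $y(wv)$ and $Y_b$. Hence $\|X_aWY_b-X_aY_b\|_1\leq2^{2-h}$. It therefore suffices to prove that $f=W(Z_{m+1}-Z_m)$ satisfies $\|f\|_{\ab}\leq C2^{-h/2}$.

Put $g=x(u)y(v)$. Since
\[
x(wu)y(wv)=g^w\,z\big(uv\,w(w-1)/2\big),
\]
the function $f$ is supported in the abelian group generated by $g$ and $z(1)$. Let $\chi$ be a character of this group, extended linearly, with $\chi(g)=e^{2\pi i\beta}$ and $\chi(z(1))=e^{2\pi i\theta}$, where $|\theta|\leq1/2$. Set $\kappa=2^m|\theta|$. If $\kappa=0$, then $\chi(f)=0$. Otherwise, summing the geometric series gives $|\chi(Z_m)|\leq\min\{1,1/(2\kappa)\}$. From $Z_{m+1}-Z_m=\frac12Z_m(z(2^m)-1)$ we then get
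\[
|\chi(Z_{m+1}-Z_m)|\leq\min\{\pi\kappa,\,1/(2\kappa)\}.
\]

On the other hand, $\chi(W)=2^{-h}\sum_we^{2\pi i\phi(w)}$, where $\phi(w)=\beta w+\theta\,2^{m-h}w(w-1)/2$. Van der Corput's second derivative test \cite[Theorem 5.9]{Ti} states that if $|\phi''|$ equals a constant $\gamma>0$, then the sum of $e^{2\pi i\phi(w)}$ over $L\geq1$ consecutive integers has modulus at most $C(L\gamma^{1/2}+\gamma^{-1/2})$. With $L=2^h$ and $\gamma=\kappa2^{-h}$, this gives
\[
|\chi(W)|\leq C2^{-h/2}(\kappa^{1/2}+\kappa^{-1/2}).
\]
Multiplying the two estimates, we find $|\chi(f)|\leq C2^{-h/2}$ for every $\chi$. So $f$ is $C2^{-h/2}$ times an atom.

The proof for the opposite order is the same, using
\[
y(wv)x(wu)=(y(v)x(u))^w\,z\big({-uv\,w(w-1)/2}\big).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:chain}
There are finitely supported probability measures $\nu_n$ on $\Gamma$, for $n\geq8$, such that
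\[
\|\nu_{n+1}-\nu_n\|_{\ab}\leq Cn2^{-n/8},\qquad\|\nu_n\|_{\ell^2(\Gamma)}\to0,\qquad\|\lambda(\nu_n)\|\to0.
\]
\end{prop}

\begin{proof}
For $\mathbf a=(a_1,\dots,a_6)$, set
\begin{align*}
P(\mathbf a)&=\mu_{12}(a_1)\,\mu_{13}(a_2)\,\mu_{23}(a_3)\,\mu_{21}(a_4)\,\mu_{31}(a_5)\,\mu_{32}(a_6),\\
P'(\mathbf a)&=\mu_{23}(a_3)\,\mu_{13}(a_2)\,\mu_{12}(a_1)\,\mu_{32}(a_6)\,\mu_{31}(a_5)\,\mu_{21}(a_4).
\end{align*}
In both products, any three consecutive factors have the form $XZY$ or $YZX$ of Lemma~\ref{lem:moves}. So part (ii) of that lemma lets us change one of the four inner exponents by one. Part (i), applied twice, lets us pass between $P$ and $P'$ when $a_2\geq a_1+a_3+h$ and $a_5\geq a_4+a_6+h$.

Let $\nu_n=P(n,3n,n,n,3n,n)$ and $h=\lfloor n/4\rfloor$. We pass from $\nu_n$ to $\nu_{n+1}$ as follows, changing one exponent at a time in steps of one.
\begin{enumerate}
\item Raise $a_3$ and then $a_4$ from $n$ to $3n$.
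\item Raise $a_2$ and then $a_5$ from $3n$ to $3n+3$.
\item Lower $a_3$ and then $a_4$ from $3n$ to $n+1$.
\item Pass from $P$ to $P'$.
\item Raise $a_1$ and then $a_6$ from $n$ to $n+1$.
\item Pass from $P'$ back to $P$.
\end{enumerate}
Each unit step is between values $m$ and $m+1$ with $n\leq m\leq3n+2$. The two neighbouring exponents are at least $n$, and their sum is at least $4n$. Since $3h+2\leq n$, Lemma~\ref{lem:moves}(ii) applies. In steps (4) and (6), Lemma~\ref{lem:moves}(i) applies because $3n+3\geq2n+2+h$. There are $8n+6$ unit steps, and the first estimate follows.

Next, $\|\nu_n\|_{\ell^2(\Gamma)}\leq\|\mu_{12}(n)\|_{\ell^2(\Gamma)}=2^{-n/2}$. Finally, the sequence $\lambda(\nu_n)$ is Cauchy in norm by the first estimate, and its limit $b$ satisfies $\tau(b^*b)=0$. Since $\tau$ is faithful on $C^*_r(\Gamma)$, we have $b=0$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
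For an inclusion of discrete groups, there are conditional expectations onto the full and the reduced $C^*$-algebras of the subgroup, and they are compatible with the quotient maps. Hence the existence of a bounded linear section, and the approximation property, both pass to subgroups. So we may assume that $\Gamma=\SL_3(\Z)$.

Write $\nu_{n+1}-\nu_n$ as a finite combination of atoms whose coefficients have total absolute value at most $\varepsilon_n$, where $\sum_nn\varepsilon_n<\infty$. Let $K_n$ be the union of the sets $K_f$ over these atoms. By Lemma~\ref{lem:atoms},
\begin{equation}\label{eq:chain}
|\langle\nu_{n+1}-\nu_n,T\rangle|\leq\varepsilon_n\sup_{b\in K_n}\|T(b)\|\leq\varepsilon_n\|T\|.
\end{equation}

\emph{Sections.} Suppose that $L\colon C^*_r(\Gamma)\to C^*(\Gamma)$ is a bounded linear section. Let $\Gamma_m$ be the image of $\Gamma$ in $\SL_3(\Z/m\Z)$. Let $N_m=\mathbb C[\Gamma_m]$, with its canonical trace $\tau_m$, and let $\pi_m\colon C^*(\Gamma)\to N_m$ be the canonical map. Set $T_m=\pi_m\circ L$. We have $\tau_m\circ\pi_m\to\tau\circ\lambda$ pointwise on $C^*(\Gamma)$, since this holds on group elements. Applying this to $s^{-1}L(\lambda(s))$ for $s\in\supp\nu_n$, we get
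\begin{equation}\label{eq:one}
\lim_{m\to\infty}\langle\nu_n,T_m\rangle=1\qquad\text{for every }n.
\end{equation}

Now fix $m$. For $\gamma\in\Gamma_m$, let $\nu_n^\gamma$ be the restriction of $\nu_n$ to the preimage of $\gamma$. Since $0\leq\nu_n^\gamma\leq\nu_n$, we have $\|\lambda(\nu_n^\gamma)\|\leq\|\lambda(\nu_n)\|$. Therefore
\[
|\langle\nu_n,T_m\rangle|=\Big|\sum_{\gamma\in\Gamma_m}\tau_m\big(\gamma^{-1}T_m(\lambda(\nu_n^\gamma))\big)\Big|\leq|\Gamma_m|\,\|L\|\,\|\lambda(\nu_n)\|,
\]
which tends to $0$ as $n\to\infty$. Summing \eqref{eq:chain} now gives $|\langle\nu_n,T_m\rangle|\leq\|L\|\sum_{i\geq n}\varepsilon_i$ for all $m$ and $n$. For large $n$, this contradicts \eqref{eq:one}.

\emph{The approximation property.} We use a telescoping argument of the kind introduced by Enflo \cite{En}. Take $N=\lambda(\Gamma)''$ and $\pi=\lambda$. The set
\[
K=\{0\}\cup\{\lambda(s)\colon s\in\supp\nu_8\}\cup\bigcup_{n\geq8}n^{-1}K_n
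\]
is compact. By \eqref{eq:chain}, every bounded operator $T$ on $C^*_r(\Gamma)$ satisfies
\[
\sup_n|\langle\nu_n,T\rangle|\leq\Big(1+\sum_ii\varepsilon_i\Big)\sup_{b\in K}\|T(b)\|.
\]
If $T(b)=\zeta(b)v$ has rank one, with $\zeta\in C^*_r(\Gamma)^*$, then Bessel's inequality gives
\[
|\langle\nu_n,T\rangle|\leq\|\zeta\|\sum_s\nu_n(s)|\tau(\lambda(s)^*v)|\leq\|\zeta\|\,\|\nu_n\|_{\ell^2(\Gamma)}\,\|v\|\longrightarrow0.
\]
Since $\langle\nu_n,\id\rangle=1$, it follows that $\langle\nu_n,\id-T\rangle\to1$ for every bounded $T$ of finite rank. Every such $T$ therefore satisfies
\[
\sup_{b\in K}\|b-T(b)\|\geq\Big(1+\sum_ii\varepsilon_i\Big)^{-1},
\]
and $C^*_r(\Gamma)$ does not have the approximation property.
\end{proof}

\end{document}
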